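# The splitting fields of association schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Norton asked in 1980 whether the eigenvalues of a commutative association scheme always lie in a cyclotomic field. We show that they need not, by an explicit example on 165 points. We then determine all possible splitting fields: they are exactly the finite Galois extensions of $\mathbb Q$ that are totally real or CM. More generally, every algebra of rational matrices closed under transposition is a direct factor of the rational adjacency algebra of a scheme. Every totally real field of degree $d$ occurs in a symmetric scheme of rank $d+3$, so there are counterexamples of rank 6.

## 1. Introduction

An *association scheme* of rank $r$ is a set of $r$ nonzero square $(0,1)$-matrices that contains $I$, sums to the all-ones matrix $J$, is closed under transposition, and spans an algebra over $\mathbb Q$. This algebra is its *rational adjacency algebra*. The scheme is *commutative* if the algebra is, and *symmetric* if the matrices are. The *splitting field* of a commutative scheme is the field generated by the eigenvalues of its matrices.

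Character values of finite groups are cyclotomic. Norton asked whether this extends to schemes, and the question is recorded by Bannai and Ito [1, p. 123]; see also [8].

> **Cyclotomic eigenvalue question.** Is the splitting field of every commutative association scheme contained in a cyclotomic field?

### Previous results

The answer was known to be positive in the following cases, among others.

- The scheme comes from a permutation group (see [4]).
- The Krein parameters are rational (Munemasa [9]).
- The scheme is quasi-thin (Herman and Rahnamai Barghi; see [4]).
- The rank is at most 4, or the scheme is nonsymmetric of rank 5 (Herman and Maleki [4]).

Herman and Maleki also found feasible noncyclotomic parameter sets of rank 5, none of which is known to be realized. Some *noncommutative* schemes have noncyclotomic eigenvalues, but the known examples have cyclotomic character values, and [5] lists the question for character values as open too. To my knowledge, no counterexample to either question was known.

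### New results

**Theorem A.** *There is a commutative scheme of rank 22 on 165 points with an eigenvalue $\theta$ satisfying*
$$\theta^3=11\,(2+4\zeta+\zeta^3+2\zeta^4),\qquad \zeta=e^{2\pi i/5}.$$
*Its symmetrization has the eigenvalue $\theta+\bar\theta$. Neither number lies in a cyclotomic field.*

A *CM field* is a totally imaginary quadratic extension of a totally real number field.

**Theorem B.** *A finite Galois extension of $\mathbb Q$ is the splitting field of a symmetric scheme if and only if it is totally real. It is the splitting field of a nonsymmetric commutative scheme if and only if it is CM.*

In particular, every symmetric group occurs as the Galois group of a scheme, and eigenvalues need not be expressible by radicals. Theorem B follows from a result that does not assume commutativity.

**Theorem C.** *Let $B\subseteq M_n(\mathbb Q)$ be a subalgebra of dimension $d\ge2$ that contains $I$ and is closed under transposition. There is a scheme whose rational adjacency algebra is isomorphic to $\mathbb Q^{d+2}\times B$. Transposition acts trivially on the first factor and in the given way on $B$.*

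**Theorem D.** *For every totally real field $K$ of degree $d\ge2$, there is a symmetric scheme of rank $d+3$ with rational adjacency algebra $\mathbb Q^3\times K$.*

Taking $K=\mathbb Q[x]/(x^3-4x+1)$ gives a scheme of rank 6 with Galois group $S_3$. By [4], the least rank of a counterexample is therefore 5 or 6. I do not decide which. All the counterexamples constructed here are imprimitive, and the question restricted to primitive schemes remains open.

### The structure of the schemes

Higashitani and Kurihara [6, Theorems 4.1 and 4.8] interpret imprimitivity as elimination. They present the adjacency algebra as $\mathbb C[\mathbf x,\mathbf y]/\mathcal I$, where $\mathbf y$ are the generators inside a block. Eliminating $\mathbf x$ gives the block scheme. Setting $\mathbf y$ equal to the valencies gives the quotient scheme. Thus the characters of the scheme are fibred over those of the block scheme, and the quotient accounts for just one fibre.

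Our schemes can be described in these terms: we keep the block and quotient schemes simple and put the desired algebra in another fibre. In Theorem C the elimination ideal is $(y^2-1)$. The fibre at $y=1$ is a scheme with integer eigenvalues. The fibre at $y=-1$ is an algebra spanned by signed matrices with disjoint supports. The main new step, Theorem 3.1, shows that this second fibre can be arbitrary. The proofs are written directly in terms of matrices and do not require the theorems of [6].

### Quoted tools

Besides textbook algebra and number theory, we use three results. A *Hadamard order* is the order of a Hadamard matrix.

**(H)** (Paley [10].) If $q$ is an odd prime power, then $2(q+1)$ is a Hadamard order. Hence, by Dirichlet's theorem, every positive integer divides a Hadamard order. Products of Hadamard orders are Hadamard orders.

**(W1)** (Wilson [12].) Fix $e$ and $s$. Let $p\equiv1\pmod e$ be a sufficiently large prime. For $1\le x<y\le s$, choose any coset $C_{xy}$ of the subgroup of index $e$ in $\mathbb F_p^\times$. Then there are $f(1),\dots,f(s)\in\mathbb F_p$ with $f(y)-f(x)\in C_{xy}$ for all $x<y$.

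**(W2)** (Wilson [13].) Let $\Gamma$ be a $k$-regular graph with $m>0$ edges. If $N$ is sufficiently large, $k\mid N-1$ and $m\mid\binom N2$, then the edges of the complete graph on $N$ vertices can be partitioned into copies of $\Gamma$.

## 2. Proof of Theorem A

Define $\ell:\mathbb F_{11}^\times\to\mathbb Z_5$ by $\ell(2^j)=j$. Its values at $1,\dots,10$ are
$$0,1,3,2,4,4,2,3,1,0.$$
Put $(a_0,a_1,a_2)=(1,1,3)$, so that $a_0+a_1+a_2=0$ in $\mathbb Z_5$. On $X=\mathbb Z_3\times\mathbb F_{11}\times\mathbb Z_5$, assign the pair $((i,x,s),(j,y,t))$ to a relation as follows.

| Condition | Relation |
|---|---|
| $j=i,\ y=x$ | $D_u$, with $u=t-s$ |
| $j=i,\ y\ne x$ | $D'_u$, with $u=t-s$ |
| $j=i+1,\ y=x$ | $T$ |
| $j=i+1,\ y\ne x$ | $R_u$, with $u=t-s-a_i\ell(y-x)$ |

Pairs with $j=i-1$ are assigned to the transposes of $T$ and the $R_u$. This gives 22 linearly independent $(0,1)$-matrices with sum $J$, and $D_0=I$.

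For $k\in\mathbb Z_5$, these matrices preserve the space $V_k$ of functions of the form $f(i,x)\zeta^{ks}$. On $V_0$ they act inside the 6-dimensional commutative algebra $\mathbb C[\mathbb Z_3]\otimes\operatorname{span}(I_{11},J_{11})$.

To describe the other actions, let $\chi(x)=\zeta^{\ell(x)}$ and $\chi(0)=0$. For nonzero $m\in\mathbb Z_5$, put $C_m=(\chi^m(y-x))_{x,y}$. The standard character sum identities give
$$C_m^*=C_{-m},\qquad C_mJ=0,\qquad C_mC_{-m}=11I-J.$$
When $m+m'\ne0$, they also give
$$C_mC_{m'}=\mathcal J(m,m')\,C_{m+m'},\qquad \mathcal J(m,m')=\sum_w\chi^m(w)\chi^{m'}(1-w).$$
From the list of values of $\ell$,
$$\mathcal J(1,1)=\mathcal J(1,3)=\mathcal J(3,1)=2+4\zeta+\zeta^3+2\zeta^4=:\mu,\qquad \mu\bar\mu=11.$$

Fix $k\ne0$, and let $\mu_k$ be the image of $\mu$ under $\zeta\mapsto\zeta^k$. Let $Z$ be the $3\times3$ block matrix with $C_{ka_i}$ in position $(i,i+1)$ and zeros elsewhere. Put $\Pi=I_3\otimes J_{11}/11$. Then
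$$Z^2=\mu_kZ^*,\qquad ZZ^*=Z^*Z=11(I-\Pi),\qquad Z\Pi=\Pi Z=0.$$
So $I,\Pi,Z,Z^*$ span a commutative algebra. On $V_k$, the matrices $D_u$, $D_u+D'_u$, $T$ and $R_u$ act as $\zeta^{ku}I$, $11\zeta^{ku}\Pi$, $0$ and $\zeta^{ku}Z$, respectively. Their transposes act as the adjoints.

The 22 matrices therefore lie in a commutative algebra of dimension at most $6+4\cdot4=22$. They span it, and so they form a commutative scheme. For $k=1$ we have $Z^3=11\mu(I-\Pi)$. Hence $R_0$ has an eigenvalue $\theta$ with $\theta^3=11\mu$ and $\theta\bar\theta=11$.

The prime 11 is unramified in $\mathbb Q(\zeta)$. At any prime dividing $\mu$, the number $11\mu$ thus has valuation 2, so $x^3-11\mu$ is irreducible over $\mathbb Q(\zeta)$. Its discriminant $-27(11\mu)^2$ is not a square there, so its Galois group is $S_3$. It follows that this cubic has no root in any cyclotomic field containing $\zeta$. Hence $\theta$ has degree 3 over every such field.

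Merging each relation with its transpose gives a symmetric scheme, in which $R_0+R_0^{\mathsf T}$ has the eigenvalue $\theta+\bar\theta$. This number is not cyclotomic, because $\theta$ is a root of $x^2-(\theta+\bar\theta)x+11$. ∎

## 3. Prescribing the entries of a space of matrices

Let $U\subseteq M_n(\mathbb Q)$ be a nonzero space of traceless matrices, closed under transposition. Put
$$\langle a,b\rangle=\tfrac1n\operatorname{tr}(ab^{\mathsf T}),\qquad E=\operatorname{Hom}(U,\mathbb Q),\qquad v^*(a)=v(a^{\mathsf T})\quad(v\in E).$$

A *model* of $U$ on a finite set $S$ is a map $\rho:U\to M_S(\mathbb Q)$ such that:

- $\rho(a)=O(a\otimes I_m)O^{\mathsf T}$ for a fixed $m$ and a fixed real orthogonal matrix $O$;
- every $\rho(a)$ has zero diagonal.

The *label* of $(x,y)$ is the functional $\rho_{xy}\in E$ given by $a\mapsto\rho(a)_{xy}$. Thus $\rho_{yx}=\rho_{xy}^*$. An *edge* is an unordered pair with nonzero label. Direct sums of models are models.

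**Theorem 3.1.** *Let $v_1,\dots,v_k\in E$ be nonzero, with $v_j^*=\pm v_j$. Suppose there are positive rationals $c_j$ such that*
$$\sum_jc_jv_j(a)v_j(b)=\langle a,b\rangle\qquad(a,b\in U).\tag{1}$$
*Then, for some positive rational $t$, there is a model with all labels in $\{0,\pm tv_1,\dots,\pm tv_k\}$.*

We start with any model and repeatedly replace labels $u,v$ by $u+v,u-v$. By the parallelogram law, the only additive invariants of this move are quadratic forms. Condition (1) says that these invariants have the right values.

**Lemma 3.2.** *A model exists.*

*Proof.* Replacing each $a$ by $a\otimes I$, we may assume by (H) that there is a Hadamard matrix $H$ of order $n$. The "shift-and-multiply" vectors, familiar from quantum information theory,
$$n^{-1/2}\sum_{j\in\mathbb Z_n}H_{ij}\,e_j\otimes e_{j+l}\qquad(i,l\in\mathbb Z_n),$$
form an orthonormal basis. In this basis $a\otimes I_n$ is rational, and each diagonal entry is $\operatorname{tr}(a)/n=0$. ∎

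Introduce symbols $[v]$ for $v\in E$, subject only to $[v]=[-v]=[v^*]$ and $[0]=0$. Let $\mathcal P$ be the set of their finite linear combinations with nonnegative rational coefficients. The *profile* of a model is
$$\sum_{\{x,y\}}[\rho_{xy}]\in\mathcal P.$$
Define the dilation $t_*$ by $t_*[v]=[tv]$. Call $\mu\in\mathcal P$ *realizable* if $c\,t_*\mu$ is a profile for some positive rationals $c$ and $t$.

**Lemma 3.3 (parallelogram move).** *Let $\gamma\in\mathcal P$, $u,v\in E$ and $c\in\mathbb Q_{>0}$. If one of*
$$\gamma+c([u]+[v]),\qquad \gamma+\tfrac c2([u+v]+[u-v])\tag{2}$$
*is realizable, then so is the other.*

*Proof.* The two expressions coincide if $u$ or $v$ is zero, so assume neither is.

Suppose the first is realizable. After rescaling and taking direct sums, we may assume that it is the profile of a model $\rho$ on $S$, and that $c$ is an integer. Orient the edges and divide them into $m$ groups as follows. Each of $c$ groups consists of two edges, labelled $\pm u$ and $\pm v$. Every remaining edge is a group by itself, and these edges account for $\gamma$.

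Choose a large prime $p\equiv1+2m\pmod{4m}$. The subgroup $C$ of index $2m$ in $\mathbb F_p^\times$ has odd order, so its cosets can be written $\pm C_1,\dots,\pm C_m$. By (W1) there is an injection $f:S\to\mathbb F_p$ with $f(y)-f(x)\in C_g$ for every oriented edge $(x,y)$ in group $g$.

Choose $r$ so that $h=r|C||S|$ is a Hadamard order, and put $\Omega=\{1,\dots,r\}\times C\times S$. The sets
$$\{(w+\lambda f(x)e_j;\ j,\lambda,x):x\in S\},\qquad w\in\mathbb F_p^r,\quad 1\le j\le r,\quad \lambda\in C,$$
partition $\mathbb F_p^r\times\Omega$. Place a copy of $\rho$ on each. Regard the resulting model as a block matrix indexed by $\mathbb F_p^r$, with blocks of order $h$.

The block $(z,z')$ is zero unless $z'-z=\delta e_j$ for some $j$ and some $\delta\ne0$. In that case, after interchanging $z$ and $z'$ if necessary, $\delta\in C_g$ for a unique $g$. The block then has exactly one nonzero entry for each edge $(x,y)$ in group $g$. This entry is $\rho_{xy}$, and it lies in row $(j,\lambda,x)$, where
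$$\lambda=\frac{\delta}{f(y)-f(x)}.$$
The row determines $f(y)$, so two edges of a group occupy different rows. Each group is associated with the same number of pairs $\{z,z'\}$.

Conjugate by $I\otimes H/\sqrt h$, where $H$ is a Hadamard matrix of order $h$. The result is again a model. A block with a single entry $w$ becomes a block with $h^2$ entries $\pm w/h$. A block with two entries $\pm u,\pm v$ becomes a block with entries $(\pm u\pm v)/h$. Since distinct columns of $H$ are orthogonal, the two signs agree in exactly half of the positions. The new profile is therefore a positive multiple of
$$(1/h)_*\bigl(\gamma+\tfrac c2([u+v]+[u-v])\bigr).$$

Conversely, suppose the second expression is realizable. The move just proved replaces $\frac c2([u+v]+[u-v])$ by $\frac c4([2u]+[2v])$. It also replaces each term $a[w]=\frac a2([w]+[w])$ of $\gamma$ by $\frac a4[2w]$. Thus $\frac14\,2_*(\gamma+c[u]+c[v])$ is realizable. ∎

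Let $L\subset E$ be a lattice of full rank that is stable under $*$. Let $\mathcal P_L$ consist of the elements of $\mathcal P$ supported on $L$. Write $\sim$ for the equivalence relation on $\mathcal P_L$ generated by the pairs (2) with $u,v\in L$ and $\gamma\in\mathcal P_L$. It is compatible with addition and with multiplication by positive rationals. By Lemma 3.3, it preserves realizability.

Let $L(\mu)$ be the group generated by all $v$ such that $[v]$ occurs in $\mu$. A quadratic form $\phi$ on $E$ is *invariant* if $\phi(v^*)=\phi(v)$. Such a form extends linearly to $\mathcal P$ by $\phi([v])=\phi(v)$.

**Lemma 3.4.** *Suppose $L(\mu)=L$.*

*(a) For each $\beta\in\mathcal P_L$ and every sufficiently large integer $m$, there is $\gamma\in\mathcal P_L$ with $m\mu\sim\beta+\gamma$.*

*(b) If $L(\nu)=L$ and $\phi(\mu)=\phi(\nu)$ for every invariant quadratic form $\phi$, then $\mu\sim\nu$.*

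*Proof.* (a) Consider the set of $w\in L$ for which $m\mu\sim[w]+\gamma$ for some $m$ and $\gamma$. It contains a generating set of $L$. It is closed under sums and differences, because $2[u]+2[v]\sim[u+v]+[u-v]$. So it equals $L$, and (a) follows by addition.

(b) Let $\mathcal R$ be the rational span of the elements
$$2[u]+2[v]-[u+v]-[u-v]\qquad(u,v\in L).$$
A linear functional on the span of $\mathcal P_L$ that vanishes on $\mathcal R$ is a $*$-invariant function $\phi:L\to\mathbb Q$ satisfying the parallelogram law. By the argument of Jordan and von Neumann [7], $\frac14(\phi(u+v)-\phi(u-v))$ is biadditive. Hence $\phi$ is the restriction of an invariant quadratic form on $E$. The hypothesis now gives $\mu-\nu\in\mathcal R$.

We can therefore write $\mu-\nu=\alpha-\beta$ with $\alpha,\beta\in\mathcal P_L$ and $\alpha\sim\beta$. Then $\mu+\beta=\nu+\alpha\sim\nu+\beta$. Iterating gives
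$$m\mu+\beta\sim m\nu+\beta.\tag{3}$$
By (a), choose $m$ with $m\mu\sim\beta+\gamma$ and $m\nu\sim\beta+\gamma'$. Adding $\gamma$ to (3) gives $2m\mu\sim m\mu+m\nu$. Adding $\gamma'$ instead gives $m\mu+m\nu\sim2m\nu$. Hence $\mu\sim\nu$. ∎

*Proof of Theorem 3.1.* We may multiply all the $v_j$ by a common positive rational at any stage, adjusting the $c_j$ accordingly. Let $L'$ be the lattice that they generate. It has full rank by (1). We first find a model whose labels generate exactly $L'$.

Start with any model, and let $L$ be the lattice generated by its labels. It has full rank because models are injective. After rescaling the $v_j$, we have $NL\subseteq L'\subseteq L$ for some integer $N\ge2$. Apply Lemma 3.4(a) with $\beta=\sum_j[v_j]$, and then Lemma 3.3. After rescaling $L$ and the $v_j$ together, we obtain a model $\rho$ with all labels in $L$, in which every $v_j$ occurs up to sign.

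Choose $\alpha,\alpha'\in\{0,1\}^{4N-1}$, each of weight $2N$, with $\alpha\cdot\alpha'=1$. The matrices
$$O=I-\frac{\alpha\alpha^{\mathsf T}}N,\qquad O'=I-\frac{\alpha'\alpha'^{\mathsf T}}N$$
are symmetric and orthogonal. Their product has the entry $N^{-2}$ in any position whose row belongs only to the support of $\alpha$ and whose column belongs only to that of $\alpha'$.

Fix $j$ and an edge $\{x,y\}$ labelled $\pm v_j$. Conjugate $\rho\otimes I_{4N-1}$ by the block diagonal matrix with $O$ at $x$, $O'$ at $y$, and $I$ elsewhere. The new labels lie in
$$N^{-1}L\ \cup\ N^{-2}\mathbb Zv_j\ \subseteq\ N^{-2}L',$$
and one of them is $\pm N^{-2}v_j$. The labels of the direct sum of these models, over all $j$, generate exactly $N^{-2}L'$. Rescaling the $v_j$ once more, we have a model whose profile $\mu$ satisfies $L(\mu)=L'$. Call this model $\rho$ and its index set $S$.

For $a,b\in U$,
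$$\sum_{x,y}\rho_{xy}(a)\rho_{xy}(b)=\operatorname{tr}\bigl(\rho(a)\rho(b)^{\mathsf T}\bigr)=|S|\langle a,b\rangle.$$
The functions $v\mapsto v(a)v(b)$ span the quadratic forms on $E$. By (1), every invariant form therefore takes the same value on $\mu$ as on
$$\nu=\frac{|S|}2\sum_jc_j[v_j].$$
Since $L(\nu)=L'$, Lemma 3.4(b) shows that $\nu$ is realizable. ∎

## 4. Proofs of Theorems C and B

### Proof of Theorem C

Let $U$ be the traceless part of $B$. Choose an orthogonal basis $b_1,\dots,b_{d-1}$ of $U$ in which each matrix is symmetric or skew-symmetric. Its dual basis satisfies the hypotheses of Theorem 3.1 with $c_i=\langle b_i,b_i\rangle$.

The resulting model extends, by its defining formula, to an injective algebra homomorphism $\rho:B\to M_S(\mathbb Q)$ that preserves $I$ and transposition. After rescaling the $b_i$, the matrices $\rho(b_i)$ are nonzero $(0,\pm1)$-matrices with zero diagonal and disjoint supports. Give an edge *colour $i$* if it lies in the support of $\rho(b_i)$. We now rearrange the model so that the supports become relations of a scheme.

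**Choosing the size.** By taking direct sums, assume that $s_0=|S|$ is a Hadamard order. Put $Q=3^{2^j}$, with $j$ so large that $Q>(2^js_0)^3$. Replace $\rho$ by the direct sum of $2^j$ copies. Then $Q>|S|^3$, and
$$h:=|S|\,\frac{Q-1}2=s_0\prod_{i=0}^{j-1}2\bigl(3^{2^i}+1\bigr)$$
is a Hadamard order by (H).

**The quotient scheme.** Choose an injection $g:S\to\mathbb F_Q$ such that the sums $g(x)+g(y)$ are distinct for distinct 2-subsets $\{x,y\}$. This can be done greedily, since each step excludes at most $|S|^3$ values. Put $Y=\mathbb F_Q^2$ and $f(x)=(g(x),g(x)^2)$. The vector $f(y)-f(x)$ has slope $g(x)+g(y)$, so different edges have different directions.

For $i\ge1$, let $\Sigma_i$ be the set of directions of the edges of colour $i$. Let $\Sigma_0$ consist of the remaining directions, which include the vertical one. For a direction $l$, let $P_l$ be the matrix of the equivalence relation on $Y$ whose classes are the lines in that direction. Put
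$$G_i=\sum_{l\in\Sigma_i}(P_l-I).$$
We have $P_l^2=QP_l$, and $P_lP_{l'}=J$ for $l\ne l'$. Hence $I,G_0,\dots,G_{d-1}$ form a symmetric scheme with integer eigenvalues. So do
$$I,\qquad I_Y\otimes(J_h-I_h),\qquad G_i\otimes J_h\quad(0\le i<d).$$
Let $\mathfrak C\cong\mathbb Q^{d+2}$ be the rational adjacency algebra of the latter scheme.

**The signed fibre.** Choose $\Lambda$ with $\mathbb F_Q^\times=\Lambda\sqcup(-\Lambda)$. The sets
$$\{(w+\lambda f(x);\ \lambda,x):x\in S\},\qquad w\in Y,\quad\lambda\in\Lambda,$$
partition $Y\times\Lambda\times S$. Place a copy of $\rho$ on each, and view the result as a block matrix indexed by $Y$, with blocks of order $h$.

Suppose $z'-z$ is nonzero and has the direction of an edge. The equation $z'-z=\lambda(f(y)-f(x))$ determines both the orientation of that edge and $\lambda\in\Lambda$. So the block $(z,z')$ has exactly one nonzero entry. All other blocks vanish.

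Conjugate by $I_Y\otimes H/\sqrt h$, where $H$ is a Hadamard matrix of order $h$. This gives a faithful representation $\pi$ of $B$ in which $W_i=h\pi(b_i)$ is a $(0,\pm1)$-matrix with entrywise absolute value
$$|W_i|=G_i\otimes J_h\qquad(1\le i<d).$$

**Gluing the fibres.** Let $\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $e_\pm=(I_2\pm\sigma)/2$. Define
$$\mathfrak A=(\mathfrak C\otimes e_+)\oplus(\pi(B)\otimes e_-)\cong\mathbb Q^{d+2}\times B.$$
This algebra contains the matrices
$$I\otimes I_2,\qquad I\otimes\sigma,\qquad I_Y\otimes(J_h-I_h)\otimes J_2,\qquad G_0\otimes J_h\otimes J_2,$$
$$|W_i|\otimes e_+\ \pm\ W_i\otimes e_-\qquad(1\le i<d).$$
These are $2d+2=\dim\mathfrak A$ nonzero $(0,1)$-matrices with sum $J$, so they form a basis. Transposition permutes them, because $W_i^{\mathsf T}=\pm W_i$. They form the required scheme. ∎

In the language of the introduction, $y=I\otimes\sigma$, and
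$$\mathfrak A/(y-1)\cong\mathfrak C,\qquad \mathfrak A/(y+1)\cong B.$$

### Proof of Theorem B

Necessity is known (see [4, 9]), and the argument is short. Every character $\chi$ of a commutative scheme satisfies $\chi(A^{\mathsf T})=\overline{\chi(A)}$. If $\tau$ is an automorphism of the splitting field, then $\tau\chi$ is also a character. Hence
$$\overline{\tau\chi(A)}=\tau\chi(A^{\mathsf T})=\tau\bigl(\overline{\chi(A)}\bigr).$$
Complex conjugation is thus central in the Galois group, so the field is totally real or CM. The adjacency matrices are normal, so their eigenvalues are all real exactly when the scheme is symmetric.

For sufficiency, the case of $\mathbb Q$ is trivial. Let $K$ be any totally real or CM field of degree $d\ge2$. The rational form $\operatorname{Tr}_{K/\mathbb Q}(x\bar y)$ is positive definite, and multiplication by $a$ has multiplication by $\bar a$ as its adjoint.

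For every positive rational $c$, the form $c(x_1^2+\dots+x_4^2)$ is rationally isometric to $x_1^2+\dots+x_4^2$: multiply by a rational quaternion of norm $c$. Diagonalizing the trace form therefore shows that $K^4$ has a rational orthonormal basis. This embeds $K$ in $M_{4d}(\mathbb Q)$, with conjugation acting as transposition.

Theorem C gives a commutative scheme with algebra $\mathbb Q^{d+2}\times K$. Its splitting field is the normal closure of $K$, which is $K$ itself when $K$ is Galois. ∎

## 5. Proof of Theorem D

Realize $K$ as an algebra of symmetric rational matrices, as in the preceding proof, and let $K_0$ be its traceless part. Every model of $K_0$ extends to a representation of $K$.

### Step 1. A function with $d$ values

Choose an orthogonal basis of $K_0$ whose squared norms $c_1,\dots,c_{d-1}$ are integers. By the pigeonhole principle, there are powers $q_0<q$ of 4 such that
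$$\kappa=\frac{q-q_0}{c_1+\dots+c_{d-1}}$$
is an integer. Partition $\mathbb F_q$ into $d$ classes of sizes $q_0,\kappa c_1,\dots,\kappa c_{d-1}$.

Consider the rational functions that are constant on each class, with the standard inner product. This space has the diagonal form $\langle q_0,\kappa c_1,\dots,\kappa c_{d-1}\rangle$. It is also the orthogonal sum of the constants, with form $\langle q\rangle$, and the functions of sum zero. Since $q$ and $q_0$ are squares, Witt cancellation identifies the latter subspace with $(K_0,\kappa\langle\ ,\ \rangle)$.

We obtain a function $F:\mathbb F_q\to\operatorname{Hom}(K_0,\mathbb Q)$ whose image $\Delta$ has at most $d$ elements, with
$$\sum_zF(z)=0,\qquad \sum_zF(z)(a)\,F(z)(b)=\kappa\langle a,b\rangle.$$
Let $\psi(z)=(-1)^{\operatorname{Tr}_{\mathbb F_q/\mathbb F_2}z}$. Write the Fourier expansion of $F$ as
$$F(z)=\sum_{\xi\ne0}\psi(\xi z)\hat F(\xi).$$

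### Step 2. One model for each frequency

Inside the $(q-1)$-fold Kronecker power of $K$, let $U$ be the sum of the copies of $K_0$ in the individual factors. Index these mutually orthogonal copies by $\xi\in\mathbb F_q^\times$. For $\lambda\in\mathbb F_q^\times$ and $\beta\in\mathbb F_q$, define a functional on $U$ by
$$v_{\lambda,\beta}=\bigl(\psi(\xi\beta)\hat F(\lambda\xi)\bigr)_{\xi\ne0}.$$
Orthogonality of characters in $\beta$, followed by Parseval's identity in $\lambda$, gives
$$\sum_{\lambda,\beta}v_{\lambda,\beta}(a)\,v_{\lambda,\beta}(b)=\kappa\langle a,b\rangle\qquad(a,b\in U).$$

Apply Theorem 3.1 and restrict the model to each summand. This gives models $\rho^\xi$ of $K_0$ on a common set $S$, a graph $\Gamma$ on $S$, and a rational $t>0$ with the following properties. All labels vanish off $\Gamma$. For each edge there are $\lambda$, $\beta$ and a sign $\varepsilon_{xy}$ such that
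$$\rho^\xi_{xy}=\varepsilon_{xy}\,t\,\psi(\xi\beta)\hat F(\lambda\xi)\qquad\text{for all }\xi\ne0.\tag{4}$$

For any family of models with these properties, $\Gamma$ is regular of positive valency. To see this, fix a nonzero $b\in K_0$. Since $b^2-\langle b,b\rangle I\in K_0$, every vertex $x$ satisfies
$$\sum_\xi\sum_y\rho^\xi_{xy}(b)^2=\sum_\xi\rho^\xi(b^2)_{xx}=(q-1)\langle b,b\rangle.$$
Each edge at $x$ contributes the same amount, $t^2\kappa\langle b,b\rangle/q$, to the left side.

### Step 3. Removing the signs

We show that all $\varepsilon_{xy}$ may be taken to be $1$. Let $\mathcal E$ be the edge set of $\Gamma$, let $\mathcal E_x$ be the set of $k$ edges at $x$, and put
$$\Omega=\Bigl\{\omega\in\mathbb F_q^{\mathcal E}:\sum_e\omega_e=1\Bigr\}.$$
Choose vectors $s_x\in\mathbb F_q^{\mathcal E}$ with $\psi(s_x(e)+s_y(e))=\varepsilon_{xy}$ for each edge $e=\{x,y\}$. For each $x$, let $Z_x$ be the space of vectors supported on a fixed $(k-1)$-subset of $\mathcal E_x$.

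Let $S'$ be the set of triples $(x,m,z)$ with $x\in S$, $m\in\mathbb F_q^{\mathcal E\setminus\mathcal E_x}$ and $z\in Z_x$. For $\xi\ne0$, define
$$u^\xi_{x,m,z}=q^{-(k-1)/2}\sum_{\substack{\omega\in\Omega\\ \omega=\xi m\text{ off }\mathcal E_x}}\psi\bigl((\xi z+s_x)\cdot\omega\bigr)\,e_x\otimes e_\omega.$$
For fixed $\xi$ and $x$, the summation sets partition $\Omega$ as $m$ varies. Each is parametrized by the chosen $k-1$ coordinates. By character orthogonality, the vectors $u^\xi_{x,m,z}$ form an orthonormal basis of $\mathbb R^S\otimes\mathbb R^\Omega$. Write $\rho^\xi\otimes I$ in this basis.

The entry between $(x,m,z)$ and $(y,m',z')$ vanishes unless $e=\{x,y\}$ is an edge and $m,m'$ agree on their common domain. In that case, they extend to a unique $w\in\mathbb F_q^{\mathcal E}$ with coordinate sum zero. The two summation sets then meet only in $\omega=\mathbf 1_e+\xi w$, where $\mathbf 1_e$ is the unit vector at $e$. The entry is
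$$q^{1-k}\rho^\xi_{xy}\,\psi\bigl((\xi(z+z')+s_x+s_y)\cdot(\mathbf 1_e+\xi w)\bigr)
=q^{1-k}\rho^\xi_{xy}\,\varepsilon_{xy}\,\psi(\alpha\xi+\alpha'\xi^2),$$
where $\alpha$ and $\alpha'$ do not depend on $\xi$.

In characteristic 2 we have $\psi(\alpha'\xi^2)=\psi(\sqrt{\alpha'}\,\xi)$. So the last factor merely changes $\beta$ in (4), while the factor $\varepsilon_{xy}$ cancels the sign. We have obtained models of $K_0$ on $S'$ satisfying (4) with all signs positive. From now on, $S$, $\Gamma$, $\rho^\xi$, $t$ and the valency $k$ refer to these new models. Fourier inversion gives
$$\sum_{\xi\ne0}\psi(\xi z)\rho^\xi_{xy}=tF\bigl((z+\beta)/\lambda\bigr)\in t\Delta\tag{5}$$
for every edge $\{x,y\}$ and every $z\in\mathbb F_q$.

### Step 4. The scheme

The last step follows the pattern of the Wallis and Fon-Der-Flaass constructions of strongly regular graphs [11, 2].

Powers of $q$ are eventually periodic modulo $|S|(q-1)$. We can therefore choose $1\le i<j$ so that
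$$h=\frac{q^j-q^i}{q-1}$$
is an arbitrarily large multiple of $|S|$. By (W2), the complete graph on a set $Y$ of size $hk+1$ decomposes into copies of $\Gamma$. Each point lies in exactly $h$ copies.

Let $V=\mathbb F_q^j$, and let $V'$ be a subspace of codimension $i$. Up to scalars, exactly $h$ linear forms on $V$ do not vanish identically on $V'$. For each $y\in Y$, assign representatives $\phi_{y,G}$ of these forms bijectively to the copies $G$ containing $y$.

Put $X=Y\times V$. Let $g_{y,G,\xi}$ be the function on $X$ that is supported on $\{y\}\times V$ and is given there by
$$g_{y,G,\xi}(y,v)=|V|^{-1/2}\psi\bigl(\xi\phi_{y,G}(v)\bigr)\qquad(\xi\ne0).$$
These functions form an orthonormal basis of the space $W$ of real functions that sum to zero on every set $\{y\}\times(v+V')$.

For each $G$ and $\xi$, let $K$ act through $\rho^\xi$ on the span of the functions $g_{y,G,\xi}$ with $y\in G$. Let it act as zero on $W^\perp$. Write $\pi(b)$ for the matrix of $b\in K$ in the standard basis of $\mathbb R^X$. It is symmetric.

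Let $P_1$ and $P_2$ be the matrices of the equivalence relations with classes $\{y\}\times(v+V')$ and $\{y\}\times V$, respectively. Then $\pi(1)=I-P_1/|V'|$, and $\pi(K)$ annihilates $P_1$, $P_2$ and $J$. Hence
$$\mathfrak A=\operatorname{span}_{\mathbb Q}(P_1,P_2,J)\oplus\pi(K)$$
is an algebra isomorphic to $\mathbb Q^3\times K$.

Let $b\in K_0$. The entry of $\pi(b)$ at $((y,v),(y',v'))$ is zero if $y=y'$. Otherwise, exactly one copy $G$ has $\{y,y'\}$ as an edge. By (5), the entry is
$$|V|^{-1}\sum_{\xi\ne0}\psi\bigl(\xi(\phi_{y,G}(v)+\phi_{y',G}(v'))\bigr)\rho^\xi_{yy'}(b)=\frac t{|V|}\,\delta(b)$$
for a unique $\delta\in\Delta$ independent of $b$. Let $A_\delta$ be the symmetric $(0,1)$-matrix of the pairs that give $\delta$. Then
$$\sum_{\delta\in\Delta}A_\delta=J-P_2,\qquad \pi(b)=\frac t{|V|}\sum_{\delta\in\Delta}\delta(b)A_\delta\quad(b\in K_0).$$

The symmetric $(0,1)$-matrices
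$$I,\qquad P_1-I,\qquad P_2-P_1,\qquad A_\delta\quad(\delta\in\Delta)$$
sum to $J$, and there are at most $d+3$ of them. Their span contains the $(d+3)$-dimensional algebra $\mathfrak A$. They are therefore a basis of $\mathfrak A$, and they form the required scheme. ∎

## References

The character sum identities in Section 2 can be found in [3, Chapter 8].

1. E. Bannai and T. Ito, *Algebraic Combinatorics I: Association Schemes*, Benjamin/Cummings, 1984.
2. D. G. Fon-Der-Flaass, New prolific constructions of strongly regular graphs, *Adv. Geom.* 2 (2002), 301–306.
3. K. Ireland and M. Rosen, *A Classical Introduction to Modern Number Theory*, 2nd ed., Springer, 1990.
4. A. Herman and R. Maleki, The search for small association schemes with noncyclotomic eigenvalues, *Ars Math. Contemp.* 23 (2023), #P3.02; arXiv:2110.07071.
5. A. Herman and R. Maleki, Applications of the isolating fusion algorithm to table algebras and association schemes, arXiv:2205.01810.
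6. A. Higashitani and H. Kurihara, Imprimitive association schemes and elimination theory, arXiv:2603.20989.
7. P. Jordan and J. von Neumann, On inner products in linear, metric spaces, *Ann. of Math.* 36 (1935), 719–723.
8. W. J. Martin and H. Tanaka, Commutative association schemes, *European J. Combin.* 30 (2009), 1497–1525.
9. A. Munemasa, Splitting fields of association schemes, *J. Combin. Theory Ser. A* 57 (1991), 157–161.
10. R. E. A. C. Paley, On orthogonal matrices, *J. Math. and Phys.* 12 (1933), 311–320.
11. W. D. Wallis, Construction of strongly regular graphs using affine designs, *Bull. Austral. Math. Soc.* 4 (1971), 41–49.
12. R. M. Wilson, Cyclotomy and difference families in elementary abelian groups, *J. Number Theory* 4 (1972), 17–47.
13. R. M. Wilson, Decompositions of complete graphs into subgraphs isomorphic to a given graph, *Congr. Numer.* 15 (1976), 647–659.
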